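\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\W}{W}
\DeclareMathOperator{\WR}{WR}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title[Absolute Irreducibility in Small Characteristic]{Absolute Irreducibility in Small Characteristic -- A $p$-Adic Ruppert Criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In zero or large characteristic, Ruppert's differential equation decides whether a plane curve is absolutely irreducible. The best known degree bounds in the theorems of Noether and Bertini come from this equation, and it fails in small characteristic. We repair it with the $p$-adic degeneracy condition that Mittmann, Saxena and Scheiblechner introduced for algebraic independence.

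For polynomials of degree $d$ we obtain Noether irreducibility forms of degree $O(d^2\log d)$ that are valid over every field. The previous bound was $12d^6$ (Kaltofen, 1995), and the new one is optimal up to the logarithm. We also lower the bound in the effective Bertini theorem over arbitrary fields from $2d^4$ to $O(d^2\log d)$.

As an application we remove the restriction on the characteristic from the optimal pseudorandom generators for low-degree polynomials over large fields. Over every $\F_q$, seed length $O(d\log n+\log q)$ suffices for error $O(d^2/\sqrt q)$.
\end{abstract}

\maketitle

\section{Introduction}

A polynomial over a field $k$ is \emph{absolutely irreducible} if it is irreducible over the algebraic closure $\ol k$. One needs this property to count points over finite fields, and one has to preserve it when reducing a problem in many variables to a problem in two. Two classical theorems describe how it behaves in families. By Noether \cite{Noe22}, it is detected by polynomials in the coefficients, the \emph{Noether forms}, and one set of forms over $\Z$ serves for all fields. By Bertini, it survives restriction to a general plane. In applications, what matters is the degree of the polynomials involved.

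In characteristic zero, good bounds come from a differential equation. Ruppert \cite{Rup86} showed that $f\in k[x,y]$ of degree $d$ is absolutely irreducible iff the only solutions of
\begin{equation}\label{eq:Ruppert}
\partial_y(A/f)=\partial_x(B/f),\qquad \deg A,\ \deg B<d,
\end{equation}
are the scalar multiples of $(f_x,f_y)$. This is a linear system in about $d^2$ unknowns with entries linear in $f$, and it gave him Noether forms of degree $d^2-1$. Gao \cite{Gao03} and Lecerf \cite{Lec07} extended the method to large characteristic. For $p>d(d-1)$, Lecerf proved a Bertini theorem with the optimal bound $O(d^2)$.

In small characteristic the criterion is false. The general bounds in use are still those of Kaltofen \cite{Kal95}, namely $12d^6$ for Noether forms and $2d^4$ for Bertini's theorem. Algorithms can supplement \eqref{eq:Ruppert} by an $\F_p$-linear equation of Niederreiter type \cite{Lec10}, or by higher precision \cite{BHKS09}, but we know of no better Noether forms obtained in this way.

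The same gap appears in pseudorandomness. Bogdanov \cite{Bog05} used plane sections to fool $n$-variate polynomials of degree $d$ over a large field $\F_q$ of any characteristic. With later hitting sets his seed length is $O(d^4\log n+\log q)$. The optimal length $O(d\log n+\log q)$ was reached by Derksen and Viola \cite{DV22} for $q$ growing with $n$, by Dwivedi, Guo and Volk \cite{DGV24} for $q$ exponential in $d$, and by Cohen, Doron and Goldgraber \cite{CDG26} for $q$ roughly $d^4$. All three assume large characteristic, which excludes the fields $\F_{2^s}$.

The Jacobian criterion for algebraic independence fails in small characteristic for a similar reason. Mittmann, Saxena and Scheiblechner \cite{MSS12} repaired it by lifting to the Witt vectors and asking whether each coefficient of a lifted Jacobian is divisible by one more power of $p$ than its exponent vector. We apply their test to \eqref{eq:Ruppert}.

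E.g., the polynomial $f=x^py+1$ is absolutely irreducible, but $f_x=0$, so $(A,B)=(0,1)$ is a spurious solution. Clear denominators with $f^{p^2}$ and compute over $\Z$. Then the coefficient of $x^{p(p-1)}y^p$ in $xy\,\partial_x(f^{p^2-1})$ is $p(p-1)\binom{p^2-1}{p-1}$. Both exponents are divisible by $p$, while the coefficient is not divisible by $p^2$. So the test rejects this solution. We show that it rejects every spurious solution, and rejects most of them early.

\subsection{Main results}

Let $k$ be a perfect field of characteristic $p$ and $\W(k)$ its ring of Witt vectors. Write $v_p(a,b):=\min\{v_p(a),v_p(b)\}$.

{\bf [Degeneracy]} Following \cite{MSS12}, a polynomial in $\W(k)[x,y]$ is \emph{$\ell$-degenerate} if, for all $a,b$, its coefficient of $x^ay^b$ is divisible by $p^{\min\{v_p(a,b)+1,\,\ell\}}$.

{\bf [Witt-Ruppert polynomial]} For $f,A,B\in k[x,y]$ with lifts $\hat f,\hat A,\hat B\in\W(k)[x,y]$, and $\ell\ge1$, put
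\[
\WR_\ell(f;A,B):=xy\Bigl(\partial_y\bigl(\hat f^{p^\ell-1}\hat A\bigr)-\partial_x\bigl(\hat f^{p^\ell-1}\hat B\bigr)\Bigr).
\]

\begin{thm}[Witt-Ruppert criterion]\label{thm:Criterion}
Let $f\in k[x,y]$ have degree $d\ge2$, and let $p^\ell>d(d-1)$. The pairs $(A,B)$ of degree less than $d$ for which $\WR_\ell(f;A,B)$ is $\ell$-degenerate form a $k$-vector space that does not depend on the lifts. It has dimension one if and only if $f$ is absolutely irreducible.
\end{thm}

For $p>d(d-1)$ one may take $\ell=1$, which is Ruppert's criterion. In general the conditions can be written as a single linear system over $\Z$, and its minors give our main result.

\begin{thm}[Noether forms]\label{thm:Noether}
Let $n,d\ge2$. There is a finite set of forms over $\Z$ in the coefficients of a general polynomial of degree $d$ in $n$ variables, each of degree at most
\[
\Delta(d):=d^2(1+2\log_2d),
\]
with the following property. Over any field, a polynomial $f$ of degree at most $d$ is absolutely irreducible of degree $d$ if and only if one of the forms is nonzero at $f$. In characteristic $p$, the forms of degree at most $d^2(2+4\log_pd)$ suffice.

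Conversely, if $d=p^s+1$ with $s\ge1$, then every set of polynomials with this property over $\ol{\F}_p$ has a member of degree at least $d^2-d+1$.
\end{thm}

So the right exponent of $d$ is $2$. We do not know whether the logarithm is needed. The count behind Theorem \ref{thm:Noether} also works for plane sections.

\begin{thm}[Effective Bertini]\label{thm:Bertini}
Let $k$ be any field and $f\in k[x_1,\dots,x_n]$ absolutely irreducible of degree $d\ge2$. Let $b,c\in k^n$ be such that $f(c+yb)$ has $d$ distinct roots in $\ol k$. Then there is a nonzero polynomial $\Psi$ over $\ol k$, of degree at most $d^2(1+\ln d)$, such that $f(c+xa+yb)$ is absolutely irreducible whenever $\Psi(a)\ne0$.

If $a,b,c$ are drawn uniformly from $S^n$ for a finite $S\subseteq k$, then $f(c+xa+yb)$ is absolutely irreducible of degree $d$ with probability at least $1-d^2(3+\ln d)/|S|$.
\end{thm}

A multiset $\mathcal G\subseteq\F_q^n$ \emph{fools} $f$ with error $\varepsilon$ if the value distributions of $f$ on $\mathcal G$ and on $\F_q^n$ have statistical distance at most $\varepsilon$. Its \emph{seed length} is $\log|\mathcal G|$.

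\begin{thm}[Pseudorandom generator]\label{thm:PRG}
For all $n,d\ge2$ and every prime power $q$, there is an explicit multiset $\mathcal G\subseteq\F_q^n$ of seed length $O(d\log n+\log q)$ that fools all polynomials of degree at most $d$ with error $O(d^2/\sqrt q)$. The implied constants are absolute.
\end{thm}

Thus $q\ge Cd^4/\varepsilon^2$ gives error $\varepsilon$ in every characteristic. The field size comes from Theorem \ref{thm:Noether}. With Kaltofen's forms, the same proof would need $q$ of order about $d^8$.

\subsection{Our approach}

Equation \eqref{eq:Ruppert} says that $\omega=(A\,dx+B\,dy)/f$ is closed. Then the residue $r$ of $\omega$ along the curve $f=0$ has derivative zero. In characteristic $p$ this only makes $r$ a $p$-th power.

Over $\Z$, a suitable derivative of $d\omega$ is divisible by $m$, and the quotient $T_m\omega$ makes sense in every characteristic. We show that $\ell$-degeneracy is the vanishing of $T_1,T_p,\dots,T_{p^{\ell-1}}$, and that this makes $r$ a $p^\ell$-th power. By B\'ezout's theorem $r$ has at most $d(d-1)$ poles, which bounds the number of levels. Perron's bound plays the same role in \cite{MSS12}.

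The equations of level $i$ have degree about $2p^i$ in the coefficients of $f$, and this can be of order $d^2$. However, only $d^2/p^i$ dimensions of spurious solutions survive until level $i$. Hence each level adds only $O(d^2)$ to the degree of a well-chosen minor. This trade-off is the main new point.

Theorem \ref{thm:Bertini} uses no lifts. We take the linear system of Hensel recombination \cite{BHKS09,Lec07} and prove the same trade-off, with $x$-adic precision in place of $p$-adic level.

Theorem \ref{thm:PRG} follows an established plan. Restriction to planes is from \cite{Bog05}, and the reduction to indecomposable polynomials is from \cite{DV22}. The union bound over sets of branches is from \cite{DGV24}, and the use of polynomials in an extra variable as coordinates is from \cite{CDG26}. We supply ingredients for this plan that hold in all characteristics.

\subsection{Organization}

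Section \ref{sec:Prelim} collects tools, and \S\ref{sec:Classical} reviews Ruppert's criterion in terms of residues. Theorem \ref{thm:Criterion} is proved in \S\ref{sec:WR}. The other three theorems are proved in \S\S\ref{sec:Noether}--\ref{sec:PRG}. Appendix \ref{app} contains the lower bound and an estimate for the coefficients of the forms.

\section{Preliminaries}\label{sec:Prelim}

Throughout, $D:=d(d-1)$. We write $N:=d(d+1)$ for the dimension of the space of pairs $(A,B)$ of bivariate polynomials of degree less than $d$.

\subsection{Divided derivatives and Witt vectors}

The Hasse derivatives of $u$ are defined by
\[
u(x+s,y+t)=\sum_{i,j}(\partial^{i,j}u)\,s^it^j.
\]
This makes sense for polynomials, power series and their quotients, and it commutes with translations. In characteristic $p$, multiplication by a $p^\ell$-th power commutes with $\partial^{i,j}$ when $i,j<p^\ell$.

Of $\W(k)$, for $k$ perfect, we only need that it is a discrete valuation ring of characteristic zero with uniformizer $p$ and residue field $k$.

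\subsection{Minors of small degree}

\begin{lem}[Greedy minor]\label{lem:Minor}
Let $M$ be a matrix with $h$ columns over a polynomial ring, such that each row consists of forms of one degree. Let $\xi$ be a point at which the kernel of $M$ has dimension one. Let $\nu(\sigma)+1$ be the dimension of the kernel, at $\xi$, of the rows of degree less than $\sigma$. Then some minor of order $h-1$ is nonzero at $\xi$ and has degree $\sum_{\sigma\ge1}\nu(\sigma)$.
\end{lem}
\begin{proof}
Choose a basis of the row space of $M(\xi)$ greedily, in order of increasing degree. It has $h-1$ rows, of which $\nu(\sigma)-\nu(\sigma+1)$ have degree $\sigma$. Some maximal minor of these rows is nonzero at $\xi$. Its degree is $\sum_\sigma\sigma\bigl(\nu(\sigma)-\nu(\sigma+1)\bigr)=\sum_{\sigma\ge1}\nu(\sigma)$.
\end{proof}

\subsection{Polynomials over finite fields}

The next three results are needed only in \S\ref{sec:PRG}.

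\begin{lem}[Weil bound \cite{AP96}]\label{lem:Weil}
An absolutely irreducible $f\in\F_q[x,y]$ of degree $e\ge1$ has at least $q+1-e-(e-1)(e-2)\sqrt q\ge q-e^2\sqrt q$ zeros in $\F_q^2$.
\end{lem}

\begin{lem}[Decomposition \cite{BDN09}]\label{lem:Decomp}
Let $n\ge2$. Every nonconstant $f\in\F_q[x_1,\dots,x_n]$ can be written as $g(h)$, with $g\in\F_q[T]$ and $h\in\F_q[x_1,\dots,x_n]$, such that $h-t$ is irreducible over $\ol{\F_q(t)}$.
\end{lem}

Here one takes $h$ indecomposable over $\F_q$. It stays indecomposable over $\ol{\F}_q$ because $\F_q$ is perfect, and then the Bertini--Krull theorem applies.

\begin{lem}[Hitting sets \cite{GX14}]\label{lem:HSG}
There is an absolute constant $c_0\ge1$ with the following property. For $n\ge2$, $d\ge1$, $0<\delta<1$ and every prime power $Q\ge c_0d/\delta$, there is an explicit multiset in $\F_Q^n$ of size $(n^d/\delta)^{O(1)}$ such that every nonzero polynomial of degree at most $d$ vanishes on at most a $\delta$-fraction of it.
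\end{lem}

The same multiset works for polynomials over any extension of $\F_Q$. To see this, expand the coefficients in an $\F_Q$-basis.

\section{The classical Ruppert criterion}\label{sec:Classical}

Let $k$ be algebraically closed and $f\in k[x,y]$ irreducible of degree $d$. One of $f_x,f_y$ is nonzero, since otherwise $f$ would be constant or a $p$-th power. After exchanging the variables and translating, we may assume $f(0,0)=0\ne f_y(0,0)$. Then $f=wU$ in $k[[x,y]]$, where $w=y-\phi(x)$ with $\phi(0)=0$, and $U$ is a unit.

Let $K$ be the function field of the curve $f=0$, embedded in $k((x))$ by $y\mapsto\phi(x)$. In characteristic $p$, the kernel of $d/dx$ on $K$ is $K^p$. By induction,
\begin{equation}\label{eq:Powers}
K\cap k((x^{p^\ell}))=K^{p^\ell}.
\end{equation}

View $f_y$ as a section of $\mathcal O(d-1)$ on the normalization of the projective curve. It is nonzero, and its divisor of zeros $E$ has degree $D$. The \emph{residue} of $(A,B)$ is $r:=B/f_y\in K$. Since $\deg B<d$, it lies in the Riemann--Roch space $L(E)$.

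\begin{lem}[Residues]\label{lem:Residue}
Let $(A,B)$ solve \eqref{eq:Ruppert}, and put $\omega:=(A\,dx+B\,dy)/f$. Then $r'=0$, and
\[
\omega=r(x)\,\frac{dw}{w}+\omega_0,
\]
where $\omega_0$ has coefficients in $k[[x,y]]$. If $r=0$, then $A=B=0$.
\end{lem}
\begin{proof}
We have $k[[x,y]]=k[[x,w]]$ and $U(x,\phi)=f_y(x,\phi)$. Hence, modulo $k[[x,y]]$, we have $B/f\equiv r/w$ and $A/f\equiv r_1/w$ for some $r_1\in k[[x]]$. Therefore
\[
0=\partial_y(A/f)-\partial_x(B/f)\equiv-\frac{r_1+r\phi'}{w^2}-\frac{r'}{w}.
\]
This gives $r'=0$ and $r_1=-r\phi'$, which is the stated form of $\omega$. If $r=0$, then $A$ and $B$ vanish on the branch $y=\phi(x)$. So both are divisible by $f$, and they are zero for degree reasons.
\end{proof}

In characteristic zero, $r$ is thus a constant, and the solutions of \eqref{eq:Ruppert} form a line. This is Ruppert's theorem for irreducible $f$.

\section{The Witt-Ruppert criterion}\label{sec:WR}

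We first prove a criterion in terms of linear operators, and then translate it into degeneracy.

\subsection{The Witt-Ruppert operators}

\begin{defn}
For $\omega=u\,dx+v\,dy$ and $m\ge1$, let
\[
T_m\omega:=\partial^{m-1,m}u-\partial^{m,m-1}v.
\]
In characteristic $p$, let $V_\ell(f)$ be the space of pairs $(A,B)$ of degree less than $d$ such that $T_{p^i}\bigl((A\,dx+B\,dy)/f\bigr)=0$ for all $0\le i<\ell$.
\end{defn}

Thus $V_1(f)$ is the solution space of \eqref{eq:Ruppert}. Exchanging $x$ and $y$ only changes the sign of $T_m$. Directly from the definition,
\begin{equation}\label{eq:Divided}
m\,T_m\omega=\partial^{m-1,m-1}(\partial_yu-\partial_xv).
\end{equation}

\begin{lem}[Logarithmic forms]\label{lem:Log}
Over any field, $T_m(dg/g)=0$ for every nonzero polynomial or power series $g$ and all $m\ge1$.
\end{lem}
\begin{proof}
The expression $g^{2m}T_m(dg/g)$ is a universal polynomial over $\Z$ in the Hasse derivatives of $g$. By \eqref{eq:Divided} it vanishes when $g$ has indeterminate coefficients over $\Z$. Now specialize.
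\end{proof}

\begin{lem}[Decay of solutions]\label{lem:Decay}
Let $k$ have characteristic $p$, and let $f$ be absolutely irreducible of degree $d$. Then for all $\ell\ge1$,
\[
1\le\dim V_\ell(f)\le1+D/p^\ell .
\]
\end{lem}
\begin{proof}
The conditions are linear, so we may assume $k=\ol k$ and use the setting of \S\ref{sec:Classical}. The space contains $(f_x,f_y)\ne0$ by Lemma \ref{lem:Log}.

Let $(A,B)\in V_\ell(f)$ have residue $r$. We show by induction that $r\in k[[x^{p^i}]]$ for $1\le i\le\ell$. The case $i=1$ is Lemma \ref{lem:Residue}.

Suppose that $r\in k[[x^m]]$, where $m=p^i$ and $i<\ell$. Then $r(x+s)\equiv r(x)+\tilde r(x)s^m$ modulo $s^{m+1}$, where $\tilde r:=\partial^{m,0}r$. The Leibniz rule and Lemma \ref{lem:Log} give
\[
T_m\Bigl(r\,\frac{dw}{w}\Bigr)=r\,T_m\Bigl(\frac{dw}{w}\Bigr)-\tilde r\cdot\partial^{0,m-1}\frac1w=(-1)^m\frac{\tilde r}{w^m}.
\]
We have $T_m\omega=0$ and $T_m\omega_0\in k[[x,y]]$, so $w$ divides $\tilde r(x)$. Substituting $y=\phi(x)$ gives $\tilde r=0$. If $r=\sum_jc_jx^{mj}$, then $\tilde r=\sum_jjc_jx^{m(j-1)}$. Hence $r\in k[[x^{pm}]]$, which completes the induction.

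By \eqref{eq:Powers}, $r=\rho^{p^\ell}$ for a unique $\rho\in K$. Since $r\in L(E)$, we have $\rho\in L(\lfloor E/p^\ell\rfloor)$, and this space has dimension at most $1+D/p^\ell$. The map $(A,B)\mapsto\rho$ is injective by Lemma \ref{lem:Residue}. It is semilinear for an automorphism of $k$, so it preserves dimensions.
\end{proof}

Next we write the conditions as a matrix over $\Z$. Put $f_*:=f(x+s,y+t)-f(x,y)$. By the geometric series, for $i+j=2m-1$ the polynomial $f^{2m}\partial^{i,j}(A/f)$ is the coefficient of $s^it^j$ in
\begin{equation}\label{eq:Entries}
A(x+s,y+t)\sum_{\mu=0}^{2m-1}(-f_*)^\mu f^{2m-1-\mu}.
\end{equation}
So each coefficient of $f^{2m}T_m\bigl((A\,dx+B\,dy)/f\bigr)$ is linear in $(A,B)$, and is a form of degree $2m-1$ over $\Z$ in the coefficients of $f$. Take these linear forms in $(A,B)$, for $1\le m\le D$, as the rows of a matrix $\mathcal R(f)$ with $N$ columns. We call $m$ the \emph{order} of such a row.

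\begin{lem}[Reducible polynomials]\label{lem:Reducible}
Let $k$ be any field and $d\ge2$. If $f\in k[x,y]$ has degree less than $d$, or has degree $d$ and is reducible over $\ol k$, then all minors of $\mathcal R(f)$ of size $N-1$ vanish.
\end{lem}
\begin{proof}
For $1\le e<d$, let $g$ and $h$ have degrees $e$ and $d-e$ and indeterminate coefficients over $\Z$. The forms $dg/g$ and $dh/h$ correspond to the pairs $(hg_x,hg_y)$ and $(gh_x,gh_y)$. These pairs are linearly independent over the field generated by the coefficients, and they lie in the kernel of $\mathcal R(gh)$ by Lemma \ref{lem:Log}. So the minors vanish identically on $gh$. Every $f$ in the statement is a specialization of such a product. If $\deg f<d$, take $e=1$ and specialize $g$ to $1$.
\end{proof}

\subsection{The Witt-Ruppert polynomial}

\begin{lem}[Operators and degeneracy]\label{lem:Degenerate}
Let $k$ be perfect of characteristic $p$, and let $u,v\in k[x,y]$ have lifts $\hat u,\hat v$. Then $xy(\partial_y\hat u-\partial_x\hat v)$ is $\ell$-degenerate if and only if $T_{p^i}(u\,dx+v\,dy)=0$ for all $0\le i<\ell$.
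\end{lem}
\begin{proof}
Write $\hat u=\sum\alpha_{ab}x^{a-1}y^b$ and $\hat v=\sum\beta_{ab}x^ay^{b-1}$. Both conditions can be checked for each $(a,b)$ separately, and both are empty if $ab=0$. So fix $a,b\ge1$, drop the indices, and put $e:=v_p(a,b)$.

The coefficient of $x^ay^b$ in $xy(\partial_y\hat u-\partial_x\hat v)$ is $b\alpha-a\beta$. The corresponding coefficient of $T_m$, for $m=p^i$, is the reduction of
\[
\tau_i:=\binom{a-1}{m-1}\binom bm\alpha-\binom am\binom{b-1}{m-1}\beta .
\]
By Lucas' theorem, $\binom{a-1}{m-1}$ is $1$ modulo $p$ if $m\mid a$, and $0$ otherwise. If $m\mid a$, then also $\binom am\equiv a/m$. Hence, modulo $p$:
\begin{itemize}
\item For $i<e$ we have $\tau_i\equiv0$.
\item For $i=e$ we have $\tau_e\equiv(b\alpha-a\beta)/p^e$.
\item For $i>e$, $\tau_e\equiv0$ implies $\tau_i\equiv0$. This is clear if $m$ divides neither $a$ nor $b$. If, say, $m\mid b$, then $v_p(a)=e$, so $\tau_e\equiv0$ forces $\beta\equiv0$, and $\tau_i\equiv-\binom am\beta\equiv0$.
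\end{itemize}
Thus, for $e<\ell$, both conditions say that $p^{e+1}$ divides $b\alpha-a\beta$. For $e\ge\ell$, both hold automatically.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Criterion}]
Multiplication by $f^{p^\ell}$ commutes with $T_{p^i}$ for $i<\ell$. So by Lemma \ref{lem:Degenerate}, the pairs in question are exactly those in $V_\ell(f)$. If $f$ is absolutely irreducible, this space has dimension one by Lemma \ref{lem:Decay}.

Otherwise, write $\mathcal R_\ell(f)$ for the matrix built like $\mathcal R(f)$ from the orders $1,p,\dots,p^{\ell-1}$. The proof of Lemma \ref{lem:Reducible} applies to any set of orders. Hence $\mathcal R_\ell(f)$ has rank at most $N-2$, and $\dim V_\ell(f)\ge2$.
\end{proof}

\section{Noether forms: Proving Theorem \ref{thm:Noether}}\label{sec:Noether}

\begin{proof}[Proof of the upper bound]
Let $n=2$ first. Take all minors of $\mathcal R$ of size $N-1$ whose degree is at most $\Delta(d)$. By Lemma \ref{lem:Reducible}, they vanish unless $f$ is absolutely irreducible of degree $d$. So let $f$ be absolutely irreducible of degree $d$. We must find a nonzero minor of small degree.

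In characteristic zero, the rows of order $1$ have rank $N-1$ by Lemmas \ref{lem:Residue} and \ref{lem:Log}. They give a nonzero minor of degree $N-1$.

In characteristic $p$, let $\ell$ be minimal with $p^\ell>D$. Apply Lemma \ref{lem:Minor} to the rows of orders $1,p,\dots,p^{\ell-1}$, whose kernel is the line $V_\ell(f)$. We have $\nu(1)=N-1$. For $1\le i<\ell$ and $2p^{i-1}-1<\sigma\le2p^i-1$, the rows of degree less than $\sigma$ cut out $V_i(f)$, so $\nu(\sigma)\le D/p^i$ by Lemma \ref{lem:Decay}. For larger $\sigma$ we have $\nu(\sigma)=0$. We obtain a nonzero minor of degree at most
\[
N-1+\sum_{i=1}^{\ell-1}2(p^i-p^{i-1})\frac{D}{p^i}
=d^2+d-1+2\Bigl(1-\frac1p\Bigr)D\,\lfloor\log_pD\rfloor .
\]
This is at most $d^2(2+4\log_pd)$. Since $2(1-1/p)\le\log_2p$ for every prime $p$, it is also at most $d^2+d-1+2D\log_2d\le\Delta(d)$.

Now let $n>2$. Evaluate each bivariate form at $f(c+xa+yb)$, where $a,b,c$ are vectors of indeterminates, and take the coefficients with respect to $a,b,c$. These are forms of the same degree in the coefficients of $f$. If $f$ is reducible over $\ol k$ or has degree less than $d$, then so is, or has, every plane section, and all these forms vanish. Otherwise some plane section over $\ol k$ is irreducible of degree $d$, by Bertini's theorem (reproved in \S\ref{sec:Bertini}). Then one of the forms is nonzero.
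\end{proof}

The lower bound is proved in \S\ref{app:Lower}.

\section{Plane sections: Proving Theorem \ref{thm:Bertini}}\label{sec:Bertini}

We may assume that $k$ is algebraically closed. Let $f$ be irreducible of degree $d$, and suppose that $P(y):=f(c+yb)$ has $d$ distinct roots. Scale $f$ so that $P$ is monic. The polynomial $F(X,y):=f(c+X+yb)$, where $X=(X_1,\dots,X_n)$, is irreducible of total degree $d$ and monic of degree $d$ in $y$. By Hensel's lemma,
\[
F=\prod_{\iota=1}^d(y-\phi_\iota),\qquad\phi_\iota\in k[[X]].
\]
For $I\subseteq\{1,\dots,d\}$ put $G_I:=\prod_{\iota\in I}(y-\phi_\iota)$. For $a\in k^n$ put $f_a(x,y):=F(xa,y)$.

Since $f_a$ has degree $d$ both in total and in $y$, any factorization of it has the following form, up to scalars:
\begin{equation}\label{eq:Split}
f_a=G_I(xa,y)\,G_{I^c}(xa,y),
\end{equation}
where the factors are polynomials of total degrees $|I|$ and $d-|I|$. The next lemma is the usual truncation argument from Hensel lifting.

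\begin{lem}[One set of branches]\label{lem:Subset}
For every proper nonempty $I$, there is a nonzero form $\psi_I$ of degree at most $d$ such that \eqref{eq:Split} is not such a factorization when $\psi_I(a)\ne0$.
\end{lem}
\begin{proof}
Call a term $X^\gamma y^j$ of $G_I$ \emph{excessive} if $|\gamma|\le d$ and $|\gamma|+j>|I|$. Suppose that neither $G_I$ nor $G_{I^c}$ has an excessive term. Deleting all terms with $|\gamma|>d$ then leaves nonconstant polynomials of total degrees $|I|$ and $d-|I|$. Their product is congruent to $F$ modulo $(X)^{d+1}$, so it equals $F$. This contradicts irreducibility.

Hence one of the two has an excessive term $X^\gamma y^j$. Let $\psi_I$ be the part of degree $|\gamma|$ of its coefficient of $y^j$. Then $\psi_I(a)$ is the coefficient of $x^{|\gamma|}y^j$ in the corresponding factor of \eqref{eq:Split}, and that factor has too large a degree if $\psi_I(a)\ne0$.
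\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Bertini}]
By Lemma \ref{lem:Subset}, there is $a_0\in k^n$ with $f_{a_0}$ irreducible. For $\lambda\in k^d$ put
\[
B_\lambda:=\sum_{\iota=1}^d\lambda_\iota\frac{f_a}{y-\phi_\iota(xa)}\in k[[x]][y].
\]
Let $M(a)$ be the matrix of the following linear conditions on $\lambda$: the coefficient of $x^iy^j$ in $B_\lambda$ vanishes whenever $i+j\ge d$ and $i\le D$. The row $(i,j)$ consists of forms of degree $i$ in $a$.

The all-ones vector gives $B_\lambda=\partial_yf_a$, so it always lies in the kernel. If $f_a=gh$ as in \eqref{eq:Split}, then the indicator vector of $I$ gives $B_\lambda=h\,\partial_yg$, and it lies in the kernel too. So all minors of size $d-1$ vanish when $f_a$ is reducible.

Now put $a=a_0$, let $1\le\sigma\le D+1$, and define $\nu(\sigma)$ as in Lemma \ref{lem:Minor}. A space of dimension $\nu(\sigma)+1$ contains a vector $\lambda\ne0$ with at least $\nu(\sigma)$ zero coordinates. Choose such a $\lambda$ in the kernel of the rows with $i<\sigma$. Let $B$ consist of the terms of $B_\lambda$ of total degree less than $d$, so that $B\equiv B_\lambda\pmod{x^\sigma}$. Then
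\[
B\bigl(x,\phi_\iota(xa)\bigr)\equiv\lambda_\iota\cdot(\partial_yf_a)\bigl(x,\phi_\iota(xa)\bigr)\pmod{x^\sigma}.
\]
The last factor is a unit, because $P$ has simple roots. Hence $B\ne0$. Moreover, $B$ meets $f_a$ with multiplicity at least $\sigma$ at each point $(0,\phi_\iota(0))$ with $\lambda_\iota=0$. As $f_a$ is irreducible and $\deg B<d$, B\'ezout's theorem gives $\sigma\,\nu(\sigma)\le D$.

In particular $\nu(D+1)=0$, and trivially $\nu(\sigma)\le d-1$. Lemma \ref{lem:Minor} yields a minor $\Psi$ with $\Psi(a_0)\ne0$ and
\[
\deg\Psi\le d(d-1)+\sum_{\sigma=d+1}^{D}\frac D\sigma\le d^2(1+\ln d).
\]

For the last assertion, consider the leading coefficient of $f(c+yb)$ times its discriminant. This is a polynomial in $(b,c)$ of degree at most $d+d(2d-2)\le2d^2$. It is nonzero. Indeed, for general $b$ the leading coefficient is nonzero, and the derivative of $f$ in direction $b$ is nonzero and hence coprime to $f$. Now apply the Schwartz--Zippel lemma, first to $(b,c)$ and then to $a$.
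\end{proof}

\section{Pseudorandomness: Proving Theorem \ref{thm:PRG}}\label{sec:PRG}

We may assume $q\ge d^4$, since otherwise the error bound is vacuous. Put $\delta:=2^{-d}/q$. Let $Q=q^\kappa$ be the least power of $q$ with $Q\ge2c_0d/\delta$, so that $\kappa=O(1+d/\log q)$. Fix $\theta$ with $\F_Q=\F_q(\theta)$. Its minimal polynomial can be found in time polynomial in $\kappa$, $p$ and $\log q$ \cite{Sho90}. For $a\in\F_Q^n$, let $\tilde a\in\F_q[z]^n$ be the vector of polynomials of degree less than $\kappa$ with $\tilde a(\theta)=a$.

The generator makes three independent choices.
\begin{enumerate}
\item Choose $(b,c)\in\F_Q^{2n}$ from the multiset of Lemma \ref{lem:HSG} for degree $2d$ and error $\delta$.
\item Choose $a\in\F_Q^n$ from the multiset for degree $d$ and error $\delta$.
\item Choose $(\zeta,\xi,\eta)\in\F_q^3$ uniformly.
\end{enumerate}
Its output is $\tilde c(\zeta)+\xi\,\tilde a(\zeta)+\eta\,\tilde b(\zeta)$. The seed length is $O(d\log n+\log(1/\delta)+\log q)=O(d\log n+\log q)$.

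\begin{lem}[Equidistribution]\label{lem:Equi}
Let $h\in\F_q[x_1,\dots,x_n]$ have degree $e$, where $1\le e\le d$, and let $h-t$ be irreducible over $L:=\ol{\F_q(t)}$. Then the value of $h$ at the output is within statistical distance $O(d^2/\sqrt q)$ of uniform on $\F_q$. The same holds if $a,b,c$ are instead chosen uniformly from $\F_Q^n$.
\end{lem}
\begin{proof}
In both cases, a nonzero polynomial of degree at most $2d$ in $(b,c)$, or of degree at most $d$ in $a$, vanishes with probability at most $\delta$. We use nothing else about these choices.

Since $h-t$ is irreducible over $L$, the polynomial $h$ is not a $p$-th power, so its gradient is nonzero. Let $h_e$ be its leading form. With probability at least $1-\delta$,
\[
h_e(b)\cdot\sum_ib_i\,(\partial_{x_i}h)(c)\ne0.
\]
In that case $P(y):=h(c+yb)$ has degree $e$ and $P'\ne0$. So $P-t$ has $e$ distinct roots in $L$, because a multiple root would make $t$ algebraic over $\F_q$.

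Apply Lemma \ref{lem:Subset} to $h-t$ over $L$, and take a union bound over the sets $I$. With probability at least $1-2^d\delta$ over $a$, the polynomial $h(c+xa+yb)-t$ is irreducible of degree $e$ over $L$. Altogether this fails with probability at most $2/q$. Fix $a,b,c$ for which it holds.

Consider
\[
H_{z,t}(x,y):=h\bigl(\tilde c(z)+x\,\tilde a(z)+y\,\tilde b(z)\bigr)-t.
\]
Its coefficients lie in $\F_q[z,t]$ and have degree at most $d\kappa$. By Theorem \ref{thm:Noether}, some Noether form $\Phi$ for degree $e$, of degree at most $\Delta(d)$, is nonzero at $H_{\theta,t}$. If $e=1$, let $\Phi$ be the coefficient of $y$. So $\Phi(H_{z,t})$ is a nonzero polynomial in $(z,t)$ of degree at most $d\kappa\Delta(d)$. Call $(\zeta,\tau)\in\F_q^2$ \emph{good} if it is not a zero of this polynomial. The fraction of pairs that are not good is at most
\[
\frac{d\kappa\Delta(d)}q=O\Bigl(\frac{d^3\log d}{q}\Bigl(1+\frac d{\log q}\Bigr)\Bigr)=O\Bigl(\frac{d^4}q\Bigr)=O\Bigl(\frac{d^2}{\sqrt q}\Bigr).
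\]

For a good pair, $H_{\zeta,\tau}$ is absolutely irreducible, so it has at least $q-d^2\sqrt q$ zeros by Lemma \ref{lem:Weil}. Thus $h$ takes the value $\tau$ with probability at least
\[
\pi_\tau:=q^{-3}\,(q-d^2\sqrt q)\cdot\#\{\zeta:(\zeta,\tau)\text{ is good}\}.
\]
Since $\pi_\tau\le1/q$, the distance from uniform is at most $1-\sum_\tau\pi_\tau=O(d^2/\sqrt q)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:PRG}]
Let $f$ be nonconstant of degree at most $d$, and write $f=g(h)$ as in Lemma \ref{lem:Decomp}. If $a,b,c$ are uniform, then the output is uniform on $\F_q^n$, because $\tilde c(\zeta)$ is uniform given the other choices. By Lemma \ref{lem:Equi}, the value distributions of $h$ on $\mathcal G$ and on $\F_q^n$ are therefore within $O(d^2/\sqrt q)$ of each other. Applying $g$ does not increase the distance.
\end{proof}

\section{Discussion}

The degeneracy test restores Ruppert's criterion in every characteristic, at the cost of $O(\log_pd)$ levels. For Noether forms this costs only a constant factor when $p\ge d^{\Omega(1)}$. For fixed $p$, a factor $\log d$ remains between our upper and lower bounds. Are there Noether forms of degree $O(d^2)$ in characteristic $2$? The same question is open for Theorem \ref{thm:Bertini}.

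In Theorem \ref{thm:PRG}, the condition $q\gtrsim d^4$ is the range in which the Weil bound for plane curves of degree $d$ is nontrivial. Our method says nothing about smaller fields.

\appendix

\section{Deferred proofs}\label{app}

\subsection{The lower bound in Theorem \ref{thm:Noether}}\label{app:Lower}

Let $q=p^s$ and $d=q+1$. It suffices to treat $n=2$, since a bivariate polynomial is also an $n$-variate one. For $P\in\ol{\F}_p^3$ consider the classical Frobenius net
\[
f_P:=\det\begin{pmatrix}x&y&1\\x^q&y^q&1\\P_1&P_2&P_3\end{pmatrix}.
\]
Its coefficients are linear in $P$.

Suppose that an $\F_q$-rational linear form vanishes at $P$. On the projective line defined by this form, all three rows lie in one plane, so the homogenization of $f_P$ vanishes there. Hence $f_P$ is reducible or has degree less than $d$.

On the other hand, take $P=(\alpha^q,\beta^q,1)$ and substitute $x=\alpha+X$, $y=\beta+Y$. Then
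\[
f_P=(XY^q-X^qY)+\bigl((\alpha-\alpha^q)Y^q-(\beta-\beta^q)X^q\bigr).
\]
The first form is a product of $\F_q$-rational linear forms. Choose $\alpha,\beta$ so that $(\alpha-\alpha^q:\beta-\beta^q)$ is a point outside $\mathbb P^1(\F_q)$. Then the second form is the $q$-th power of a linear form that is not proportional to a rational one. A sum of two coprime forms of consecutive degrees is irreducible, so this $f_P$ is irreducible of degree $d$.

Therefore any set of polynomials as in the theorem has a member $\Phi$ for which $\Phi(f_P)$ is a nonzero polynomial in $P$. This polynomial vanishes on all $q^2+q+1$ rational planes through the origin. Hence $\deg\Phi\ge q^2+q+1=d^2-d+1$. \qed

\subsection{Size of the coefficients}

\begin{lem}
For $n=2$, the coefficients of the forms in Theorem \ref{thm:Noether} have $O(d^2\log^2d)$ bits.
\end{lem}
\begin{proof}
Use the sum of the absolute values of the coefficients as a norm, after replacing $s,t$ by $s/d,t/d$. A monomial of degree at most $d$ in $x+s$ and $y+t$ then has norm less than $3$. For $f$ with indeterminate coefficients, $f$ and $f_*$ have norm $O(d^2)$. By \eqref{eq:Entries}, an entry in a row of degree $w$ has norm $d^{O(w)}$, also after undoing the scaling. So a minor of degree at most $\Delta(d)$ has norm at most $N!\cdot d^{O(\Delta(d))}$.
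\end{proof}

\end{document}
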